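\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\allowdisplaybreaks

\renewcommand{\H}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fD}{\mathfrak D}
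\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{On the fourth moment of newforms of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalized holomorphic newform of fixed weight and level
$p^{2m}$, where $m\ge2$ is fixed. It is shown that the fourth moment of $f$
tends to the Gaussian value $2$ as the prime $p$ tends to infinity. The result
is unconditional and involves no averaging over $f$. We deduce that the zeros
of such newforms become equidistributed if the weight also tends to infinity,
sufficiently slowly in terms of $p$.
\end{abstract}
\maketitle

\section{Introduction}

The random wave model predicts that the values of a cusp form of large
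conductor have a Gaussian distribution, and the fourth moment is a much studied
test of this prediction. For Hecke--Maass forms of large eigenvalue, the
expected asymptotic was proved under the Lindel\"of hypothesis by Buttcane and
Khan~\cite{BK2}, and for dihedral forms by Humphries and Khan~\cite{HK}.
Ki~\cite{Ki} found an essentially sharp upper bound on the modular surface, and
Zhu~\cite{Zh} has recently obtained the asymptotic there unconditionally. For
holomorphic forms the model is a complex Gaussian, so the normalized fourth
moment should tend to $2$; see \cite{BKY} for the weight aspect, and \cite{ABL}
for random wave models on surfaces of large volume.

This paper concerns the level aspect. Let $f$ be a holomorphic newform of weight
$k$, level $N$ and trivial character, and put $F(g)=(f|_kg)(i)$ for
$g\in\SL_2(\R)$. We give $\Gamma_0(N)\backslash\SL_2(\R)$ its invariant
\emph{probability} measure, scale $f$ so that $\int|F|^2=1$, and write
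$M_4(f)=\int|F|^4$. Earlier work on this quantity and on its analogue for Maass
forms includes the following.
\begin{itemize}
\item $M_4(f)\ll N^\epsilon$ on average over Maass forms of prime level, due to
Blomer~\cite{Bl}.
\item A bound by a power of $N$ for individual forms of prime level and large
fixed weight, due to Buttcane and Khan~\cite{BK1}.
\item Analogues of Sogge's $L^p$ bounds on compact quotients, due to
Marshall~\cite{Ma}.
\item $M_4(f)\ll N^{1/2+\epsilon}$ for square $N$ and for squarefree $N$, as a
consequence of the sup-norm bounds of Saha~\cite{Sa2} and of Khayutin, Nelson
and Steiner~\cite{KNS} respectively.
\item $M_4(f)\ll p^{40}N^\epsilon$ when $N$ is a power of an odd prime $p$, due
to Fischer~\cite{Fi}.
\end{itemize}
Fischer's bound is the closest to our work. It is essentially sharp when $p$ is
fixed, but it loses a power of $N$ in the \emph{horizontal} aspect, where the
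exponent is fixed and $p$ grows. We determine the limit of $M_4(f)$ in the
horizontal aspect for every even exponent that is at least $4$.

For $g,g'\in\SL_2(\R)$, let
\[
C(g,g')=j(g,i)^{-k}\,\overline{j(g',i)}^{\,-k}
\left(\frac{gi-\overline{g'i}}{2i}\right)^{-k}
\]
be the covariance of the Gaussian holomorphic form of weight $k$. Here $j$ is
the usual factor of automorphy.

\begin{theorem}\label{t:main}
Fix an even integer $k\ge2$ and an integer $m\ge2$. Let $f$ run through any
sequence of normalized newforms of weight $k$, trivial character and level
$N=p^{2m}$, with $p$ prime and $p\to\infty$.
\begin{enumerate}
\item We have $M_4(f)\to2$.
\item More generally, for any fixed $g_1,g_2,g_3,g_4\in\SL_2(\R)$,
\[
\int F(xg_1)F(xg_2)\overline{F(xg_3)F(xg_4)}\,dx\ \longrightarrow\
C(g_1,g_3)C(g_2,g_4)+C(g_1,g_4)C(g_2,g_3).
\]
\end{enumerate}
\end{theorem}

Rudnick~\cite{Ru} showed that mass equidistribution implies the
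equidistribution of the zeros of eigenforms of level one and large weight.
Soundararajan asked for an analogue for newforms of large level. The question
is recorded in \cite{Ne1}, where it is explained why mass equidistribution
after projection to level one does not seem to suffice. Theorem~\ref{t:main}
gives a partial answer. For $\omega\in C_c(\H)$ put
\[
Z_f(x;\omega)=\frac{4\pi}k\sum_{z\in\H}\operatorname{ord}_z(f|_kx)\,\omega(z).
\]

\begin{theorem}\label{t:zeros}
Fix $m\ge2$. There is a function $p_0(k)$ such that along any sequence of
newforms of weight $k$, trivial character and level $p^{2m}$, with $k\to\infty$
and $p\ge p_0(k)$, we have
\[
\int\Big|Z_f(x;\omega)-\int_\H\omega\,d\mu\Big|\,dx\longrightarrow0
\qquad(\omega\in C_c(\H)).
\]
In particular the zeros of $f$ on $\Gamma_0(p^{2m})\backslash\H$ become
equidistributed after projection to $\SL_2(\Z)\backslash\H$.
\end{theorem}

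\begin{remark}
By H\"older's inequality, Theorem~\ref{t:main} gives $\|F\|_r\asymp1$ for
$1\le r\le4$, and $\|F\|_1\ge2^{-1/2}-o(1)$.
\end{remark}

\begin{remark}
We do not treat the level $p^2$, odd exponents or Maass forms, and we obtain no
rate of convergence. Theorem~\ref{t:zeros} leaves Soundararajan's question open
for fixed weight.
\end{remark}

\medskip

We now describe the proof. Write $N=q^2$. We pass from $\Gamma_0(N)$ to its
subgroup $\Gamma_0(N)\cap\Gamma_1(q)$, which has a much larger normalizer, and
apply Fourier expansions and Hecke operators to the resulting translates of
$f$. This technique was used for sup-norms by Saha~\cite{Sa1}; see also
\cite{Ma,Sa2}. The translates form a vector-valued modular form $u$ of level
one, whose components are indexed by the points of a quadric surface over a
finite ring. The newform is assembled from the components that lie over a
conic. Decompositions of this kind appear in \cite{Ne2,HNS}.

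There are then three steps. First, we prove a local formula for the fourth
moment, in the spirit of the $L^4$ arguments of Zygmund~\cite{Zy} and
C\'ordoba~\cite{Co}. It has three main terms, one for each pairing of the four
factors, and an error term that measures how much $u$ concentrates on the
quadric. Secondly, we evaluate the main terms by the method of Holowinsky and
Soundararajan~\cite{Ho,HS,So}, which was brought to the level aspect in
\cite{Ne1,NPS}. The results of \cite{NPS} concern the map $z\mapsto z$ to level
one, whereas we need $z\mapsto qz$. Thirdly, we show that the error term tends
to zero. A similar division into pairings, equidistribution and
non-concentration occurs in Zhu's work~\cite{Zh} in the eigenvalue aspect.

The third step is the critical one, since Deligne's bound only shows that the
error is $O(p^\epsilon)$. We distinguish two cases. If the absolute values of
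the Hecke eigenvalues at primes are often far from $1$, a sieve gives the
saving. If they are not, then there is an amplifier of almost full density. In
the tradition of \cite{IS,BL}, we use it to show that no set of about $p$ among
the roughly $p^2$ points of the quadric modulo $p$ carries a positive proportion
of the mass, and similarly modulo $p^j$.

\subsection*{Some notation and conventions}
\begin{itemize}
\item Until the proof of Theorem~\ref{t:zeros}, $k$ and $m$ are fixed, and
implied constants may depend on them and on $\epsilon$. The prime $p$ is large,
and
\[
q=p^m,\qquad n=\lfloor m/2\rfloor,\qquad n'=m-n.
\]
Since $m\ge2$, we have $n'\le n+1\le2n$ and $m\le2n+1\le3n$.
\item We write $\pi=\otimes\pi_v$ for the representation of $\PGL_2(\A)$
generated by $f$, and $\lambda(r)$ for its normalized Hecke eigenvalues. They
are real, they vanish when $p\mid r$, and $|\lambda(r)|\le\tau(r)$ by Deligne's
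theorem. In sums of the form $\sum(\cdots)/\ell$, the variable $\ell$ is prime.
\item We put $K=\GL_2(\Z_p)$, with its probability Haar measure, and
$K(j)=1+p^jM_2(\Z_p)$. Further, $\sn(x)=\sm1x01$, $\bar\sn(x)=\sm10x1$,
$\sa(c)=\diag(c,1)$ and $Z=\diag(1,-1)$.
\item We put $e(x)=e^{2\pi ix}$. The character $\psi$ is the $p$-component of
the standard character of $\A/\Q$. Its kernel is $\Z_p$.
\item The space $X=\SL_2(\Z)\backslash\SL_2(\R)$ carries its probability
measure, $d\mu=dx\,dy/y^2$, and $\cF$ is the standard fundamental domain for
$\SL_2(\Z)$.
\item For a real vector or matrix, $|\cdot|$ is the maximum of the absolute
values of the entries. Euler's function is $\phi$.
\end{itemize}

\section{The newvector and a quadric surface}

We begin with the possible shapes of $\pi_p$.

\begin{lemma}\label{l:types}
Either $\pi_p$ is a principal series $\chi\boxplus\chi^{-1}$, with $\chi$
unitary and both $\chi$ and $\chi^2$ of conductor $q$, or $\pi_p$ is
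supercuspidal and each of its twists has conductor at least $q^2$. The conductor
of $\ad f$ is $q^2$, and $f$ does not have complex multiplication.
\end{lemma}

\begin{proof}
As $p$ is odd, special representations of $\PGL_2(\Q_p)$ have conductor exponent
at most $2$. Every other parameter is $\chi\oplus\chi^{-1}$ or $\Ind\theta$,
where $\theta$ is a character of a quadratic extension $E$ whose restriction to
$\Q_p^\times$ is the quadratic character $\eta_E$. If $E$ is ramified, the
conductor exponent of $\theta$ is even or at most $1$, because $\theta$ is
trivial on $1+p\Z_p$. That of $\Ind\theta$ is then odd or at most $2$, so this
case does not occur. This also rules out complex multiplication, since the field
would have to be ramified at $p$.

Thus $E$ is unramified if it is present, and $\chi,\chi^2$, respectively
$\theta,\theta^2$, have conductor exponent $m$. As $\chi^2$ is ramified, $\pi_p$
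is not a complementary series. The adjoint parameter is
$1\oplus\chi^2\oplus\chi^{-2}$ or $\eta_E\oplus\Ind\theta^2$. Finally, twisting
does not change the quotient $\theta^2$ of $\theta$ by its Galois conjugate.
\end{proof}

We realize $\pi_p$ in its Kirillov model. Its vectors are functions on
$\Q_p^\times$, with
\[
(\sn(x)v)(y)=\psi(xy)v(y),\qquad(\sa(c)v)(y)=v(cy),\qquad
\|v\|^2=\int|v(y)|^2\,d^\times y,
\]
where $\Z_p^\times$ has volume $1$. The newvector is the indicator function of
$\Z_p^\times$. Let $v_0$ be its translate by $\sa(q)$, the indicator function of
$q^{-1}\Z_p^\times$. By \cite{Ca}, $v_0$ spans the space of vectors fixed by all
matrices in $K$ that are diagonal modulo $q$. In particular the Atkin--Lehner
element $\sm0110$ maps $v_0$ to $\pm v_0$.

Let $V$ be the span of $Kv_0$, and put $d=\dim V$. The group $K(m)$ acts
trivially on $V$. The representation $V$ is irreducible, because the projection
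of $v_0$ to any summand is a multiple of $v_0$. Since $\pi_p$ is isomorphic to
its complex conjugate, the uniqueness of the Kirillov model shows that the
antilinear isometry $(Jv)(y)=\overline{v(-y)}$ commutes with $\GL_2(\Q_p)$. It
fixes $v_0$ and so preserves $V$.

For $1\le j\le n$ the group $K(m-j)/K(m)$ is abelian. Hence $V$ is the
orthogonal sum of the spaces
\[
V_\xi=\{v\in V:(1+Y)v=\psi(\tr(\xi Y)/q)\,v\text{ for all }
Y\in p^{m-j}M_2(\Z_p)\},\qquad\xi\in M_2(\Z/p^j).
\]
Writing $\kappa\cdot\xi=\kappa\xi\kappa^{-1}$, we have
$\kappa V_\xi=V_{\kappa\cdot\xi}$ and $JV_\xi=V_{-\xi}$. The sum of the $V_\xi$
with lower left entry $\xi_{21}=a$ consists of the functions in $V$ supported on
$qy\in a+p^j\Z_p$.

For $b\in\Z_p^\times$, let $e_b$ be the indicator function of the set
$qy\in b+p^{n'}\Z_p$. It is a linear combination of the vectors $\sn(x)v_0$ with
$x\in\Z_p$, so it lies in $V$. We have $Je_b=e_{-b}$ and
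$v_0=\sum_be_b$, where $b$ runs over $(\Z/p^{n'})^\times$.

\begin{proposition}\label{p:structure}
There is a unit $D\in\Z_p^\times$ such that the following hold, with
\[
\cO_j=\{\xi\in M_2(\Z/p^j):\tr\xi=0,\ \xi^2=D\},\qquad
\xi_b=\begin{pmatrix}0&D/b\\b&0\end{pmatrix}.
\]
\begin{enumerate}
\item For $1\le j\le n$, the $\xi$ with $V_\xi\ne0$ form the single $K$-orbit
$\cO_j$, which has $p^{2j}(1\pm1/p)$ elements.
\item For $a\in(\Z/p^n)^\times$, the $p^{m-2n}$ vectors $e_b$ with
$b\equiv a\pmod{p^n}$ form an orthogonal basis of $V_{\xi_a}$. In particular
$d=p^{m-2n}|\cO_n|\asymp q$.
\item If $h\in K(n)$ has diagonal entries in $1+p^{n'}\Z_p$, then
$he_b=\psi(\tr(\xi_bh)/q)\,e_b$.
\item If $s\in p\Z_p$, then $(1+s\xi_b)e_b=\vartheta(s)e_b$ for a scalar
$\vartheta(s)$ that does not depend on $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
By irreducibility, the $\xi$ that occur form one orbit. Suppose that $v_0$ has a
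nonzero component in $V_\xi$, with $\xi$ taken modulo $p^n$. The diagonal
entries of $\xi$ vanish, because diagonal matrices fix $v_0$. The entry
$\xi_{21}$ is a unit by the support of $v_0$, and so is $\xi_{12}$ by the
Atkin--Lehner symmetry. Hence $\xi^2$ is a unit scalar, which defines $D$ modulo
$p^n$. Every element of $\cO_j$ has a cyclic vector and is therefore conjugate
to $\xi_1$. The size of $\cO_j$ follows from a count modulo $p$ and Hensel's
lemma. This proves (1).

The functions in $V$ supported on $qy\in a+p^n\Z_p$ are exactly those that depend
only on $qy$ modulo $q$. They form a space of dimension $p^{m-n}$, which is the
sum of $p^n$ spaces $V_\xi$. So each $V_\xi$ with $\xi\in\cO_n$ has dimension
$p^{m-2n}$. The vector $e_b$ is fixed by the diagonal matrices in $K(n')$, so it
lies in $V_{\xi_b}$. This proves (2).

Let $x,y\in p^n\Z_p$. Both $\sn(x)$ and $\bar\sn(y)$ preserve $V_{\xi_b}$. Their
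commutator is congruent to $1\pm xyZ$ modulo $q$, so it acts trivially there.
Hence $\bar\sn(y)$ preserves the eigenlines $\C e_b$ of $\sn(p^n\Z_p)$. Choose
$D$ so that $\bar\sn(y)e_1=\psi(Dy/q)e_1$ for all such $y$; this agrees with the
earlier choice modulo $p^n$. Since $e_b=\sa(1/b)e_1$, we get
$\bar\sn(y)e_b=\psi(Dy/(bq))e_b$. Now (3) follows from
\[
\begin{pmatrix}\alpha&x\\y&\delta\end{pmatrix}
=\bar\sn(y/\alpha)\,\diag(\alpha,\delta-xy/\alpha)\,\sn(x/\alpha).
\]

The element $t=1+s\xi_b$ preserves $V_{\xi_b}$. Put $E=\sm0100$ and
$E'=t^{-1}Et$, so that $E'\equiv E\pmod p$. For $x\in p^n\Z_p$,
\[
\sn(x)^{-1}t^{-1}\sn(x)t=1+x(E'-E)-x^2E(E'-E)\equiv1+x(E'-E)\pmod q.
\]
This element lies in $K(n')$. It acts trivially on $V_{\xi_b}$, since
$\tr(\xi_bE')=\tr(\xi_bE)$. So $t$ preserves $\C e_b$. Conjugation by $\sa(b)$
shows that the eigenvalue is the same as for $b=1$.
\end{proof}

We shall also need to know that $V$ has little mass near $y=0$.

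\begin{lemma}\label{l:tail}
Let $e$ run over an orthonormal basis of $V$. For every $j\ge0$,
\[
\sum_e\int_{qy\in p^j\Z_p}|e(y)|^2\,d^\times y\ll qp^{-j}.
\]
\end{lemma}

\begin{proof}
We may assume $j\ge1$. Suppose that $\pi_p$ is supercuspidal. The space $V$ is
spanned by eigenvectors of the diagonal subgroup of $K$. After translation by
$\sa(1/q)$, each of these gives a vector of level $q^2$ in a twist of $\pi_p$.
By Lemma~\ref{l:types} this is a newvector, so it is supported on $\Z_p^\times$.
The sum therefore vanishes.

Suppose that $\pi_p=\chi\boxplus\chi^{-1}$. Restriction to $qy\in p^j\Z_p$ is the
operator of averaging over $\sn(p^{m-j}\Z_p)$. We estimate its Hilbert--Schmidt
norm on the whole space of $K(m)$-fixed vectors. Represent a section $\varphi$
of the induced model by the function $h(x)=\varphi(\sm0{-1}1x)$ in $L^2(\Q_p)$,
on which $\sn(\Q_p)$ acts by translation. Take an orthonormal basis of sections,
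each supported over one point of $\mathbb P^1(\Z/q)$.

For $q$ of the basis vectors, $h$ is a multiple of the indicator function of a
coset of $q\Z_p$ in $\Z_p$. Each of them contributes $p^{-j}$. The others are
supported on $|x|_p>1$, where
$h(x)=\chi^{-2}(x)|x|_p^{-1}\varphi(\bar\sn(1/x))$. For these,
$h(cx)=\chi^{-2}(c)h(x)$ when $c\in1+p^{m-1}\Z_p$, so $h$ has integral zero over
each ball $x+xp^{m-1}\Z_p$. The averaging therefore kills the part of $h$ on
$|x|_p<p^j$. Since $\sum_h|h(x)|^2\ll q|x|_p^{-2}$, the remaining parts have
total mass $\ll qp^{-j}$.
\end{proof}

\section{A pairing principle}

For linear functionals $u,u'$ on $V$, put
\[
\langle u,u'\rangle=\sum_eu(e)\overline{u'(e)},\qquad
[u,u']=\sum_eu(e)u'(Je),\qquad\bar u(v)=\overline{u(Jv)},
\]
where $e$ runs over an orthonormal basis. Then $[u,\bar u']=\langle u,u'\rangle$
and $[\bar u,\bar u']=\overline{[u,u']}$. For $\xi\in\cO_j$ let $w_u(\xi)$ be the
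squared norm of the restriction of $u$ to $V_\xi$. We measure the concentration
of $u$ by
\[
\cE(u)=\sum_{j=1}^np^j\sum_{\xi\in\cO_j}w_u(\xi)^2.
\]
Note that $\cE(\bar u)=\cE(u)$. This section is devoted to the following local
result.

\begin{proposition}\label{p:pairing}
For any linear functionals $u_1,u_2,u_3,u_4$ on $V$,
\[
d^2\int_K\prod_{i=1}^4u_i(\kappa v_0)\,d\kappa
=[u_1,u_2][u_3,u_4]+[u_1,u_3][u_2,u_4]+[u_1,u_4][u_2,u_3]
+O\big(\max_i\cE(u_i)\big).
\]
\end{proposition}

Call a quadruple $(b_1,b_2,b_3,b_4)$ of units modulo $p^{n'}$ \emph{paired} if
it splits into two pairs with sum zero. Call it \emph{narrow} if
$b_i\equiv\pm b_1\pmod{p^n}$ for every $i$.

\begin{lemma}\label{l:orth}
If $\int_K\prod_iu_i(\kappa e_{b_i})\,d\kappa\ne0$, then the quadruple is paired
or narrow.
\end{lemma}

\begin{proof}
If the four vectors $e_{b_i}$ are eigenvectors of an element of $K$, then the
product of the eigenvalues must be $1$. Proposition~\ref{p:structure}(3) thus
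gives $\sum b_i\equiv\sum1/b_i\equiv0\pmod{p^{n'}}$. Choose lifts to
$\Z_p^\times$ with $\sum b_i=0$. Then
\[
b_1b_2b_3b_4\sum_i\frac1{b_i}=(b_1+b_2)(b_1+b_3)(b_1+b_4).
\]
The three factors on the right have sum $2b_1$, so one of them is a unit. After
relabelling, $b_1+b_4$ is a unit, and the valuations $j$ of $b_1+b_3$ and $j'$ of
$b_1+b_2$ satisfy $j\le j'$. The sum $\sum1/b_i$ has valuation $j+j'$. If $j=0$
then $j'\ge n'$ and the quadruple is paired. If $j\ge n$ it is narrow.

Suppose that $1\le j<n$. Then $b_4\equiv b_1$ and $b_2\equiv b_3\equiv-b_1$
modulo $p^j$. Put $s=p^{n-j}$ and $t=1+s\xi_{b_1}$. For
$b\equiv b_1\pmod{p^j}$, the matrix $Y=s(\xi_{b_1}-\xi_b)$ is antidiagonal and
divisible by $p^n$, and
\[
t=(1+s\xi_b)h,\qquad h=1+\frac{Y-s\xi_bY}{1-s^2D}.
\]
By parts (3) and (4) of Proposition~\ref{p:structure}, $t$ acts on $e_b$ by
\[
\vartheta(s)\,\psi\Big(c\Big(\frac b{b_1}+\frac{b_1}b-2\Big)\Big),
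\qquad c=\frac{sD}{q(1-s^2D)}.
\]
It acts on $e_{-b}=Je_b$ by the complex conjugate. The product of its eigenvalues
on the four vectors $e_{b_i}$ is therefore $\psi(cb_1\sum1/b_i)$. This equals $1$
only if $(n-j)+j+j'\ge m$. So $j'\ge n'$, and the quadruple is paired.
\end{proof}

The next lemma controls the narrow quadruples. For $a\in(\Z/p^n)^\times$ let
$v_a\in V_{\xi_a}$ be the sum of the $e_b$ with $b\equiv a\pmod{p^n}$. Every
$v_a$ is a $K$-translate of $v_1$.

\begin{lemma}\label{l:narrow}
For every linear functional $u$ on $V$ we have
$d^2\int_K|u(\kappa v_1)|^4\,d\kappa\ll\sum_{\xi\in\cO_n}w_u(\xi)^2$.
\end{lemma}

\begin{proof}
Let $K_1$ be the stabilizer of $\xi_1\in\cO_n$, and put $v=v_1/\|v_1\|$. We have
$\|v_1\|^4\asymp|\cO_n|^{-1}$ and $d=|\cO_n|\dim V_{\xi_1}$. So it suffices to
show that
\begin{equation}\label{e:cell}
\operatorname*{avg}_{\kappa\in K_1}|\langle v',\kappa v\rangle|^4
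\ll(\dim V_{\xi_1})^{-2}
\end{equation}
for all unit vectors $v'\in V_{\xi_1}$. This is trivial for even $m$.

Let $m=2n+1$, so that $\dim V_{\xi_1}=p$. Let $\mathfrak p$ be the plane in
$M_2(\Fp)$ spanned by $Z$ and $\xi_1Z$; it consists of the matrices that
anticommute with $\xi_1$. For $Y\in\mathfrak p$ let $U_Y$ be the action of
$1+p^nY$ on $V_{\xi_1}$, for some lift of $Y$. Up to scalars
$U_YU_{Y'}=U_{Y+Y'}$, and the commutator of $U_Y$ and $U_{Y'}$ is
$\psi(\tr(\xi_1[Y,Y'])/p)$. This pairing is nondegenerate on $\mathfrak p$. Hence
$\tr U_Y=0$ for $Y\ne0$, the $U_Y$ form an orthogonal basis of
$\operatorname{End}V_{\xi_1}$, and
\[
\sum_{Y\in\mathfrak p}|\langle U_Yv',v'\rangle|^2=p.
\]
For each line $\mathfrak l\subset\mathfrak p$, the $U_Y$ with $Y\in\mathfrak l$
have $p$ common eigenlines, which $K(n)$ permutes transitively. By Parseval's
identity, the average of $|\langle v',e\rangle|^4$ over unit vectors $e$ spanning
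these eigenlines is $p^{-2}\sum_{Y\in\mathfrak l}|\langle U_Yv',v'\rangle|^2$.
The sum of these averages over all $p+1$ lines is $2/p$.

Now $U_Z$ fixes $v$, so $\kappa v$ is an eigenvector for the line through
$\kappa\cdot Z$. For $t\in\Fp[\xi_1]^\times$ we have $t\cdot Z=t^2Z/\det t$. So
that line runs uniformly over an orbit of at least $(p-1)/2$ lines. The left side
of \eqref{e:cell} is therefore at most $4/(p(p-1))$.
\end{proof}

The paired quadruples lead to averages over conics.

\begin{lemma}\label{l:radon}
Let $\nu:\cO_n\to\C$, and let $\nu_j:\cO_j\to\C$ be the sum of $\nu$ over the
fibres of reduction. Put
\[
R(\kappa)=\frac{|\cO_n|}{\phi(p^n)}\sum_{a\in(\Z/p^n)^\times}\nu(\kappa\cdot\xi_a).
\]
Then $R$ has mean $\sum_\xi\nu(\xi)$ on $K$, and its variance is
$\ll\sum_{j=1}^np^j\sum_{\xi\in\cO_j}|\nu_j(\xi)|^2$.
\end{lemma}

\begin{proof}
The formula for the mean follows from transitivity; call the mean $\nu_0$. For
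traceless $h\in M_2(\Z/p^n)$ put
\[
G(h)=p^n\sum_{\tr(\xi h)=0}\nu(\xi)
=\sum_{t\bmod p^n}\sum_{\xi\in\cO_n}\nu(\xi)\,e\Big(\frac{t\tr(\xi h)}{p^n}\Big).
\]
The term $t=0$ is $\nu_0$. Every other frequency $t\xi$ has the form
$p^{n-j}t'\xi'$ with $t'\in(\Z/p^j)^\times$ and $\xi'\in\cO_j$, and it determines
$(t',\xi')$ up to sign. By Parseval's identity, the average of $|G(h)-\nu_0|^2$
over all $h$ satisfies the stated bound.

The function $G$ is invariant under scaling by units. The unit multiples of the
conjugates of $Z$ make up a proportion $\frac12(1-p^{-2})$ of all $h$. So the
same bound holds for $\int_K|G(\kappa\cdot Z)-\nu_0|^2d\kappa$. Finally,
$R(\kappa)$ is $G(\kappa\cdot Z)$ multiplied by the bounded constant
$|\cO_n|/(p^n\phi(p^n))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pairing}]
Put $\cE=\max_i\cE(u_i)$ and expand $v_0=\sum_be_b$ in each factor. The narrow
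quadruples contribute
\[
d^2\sum_{a\in(\Z/p^n)^\times/\pm1}\int_K\prod_iu_i(\kappa(v_a+v_{-a}))\,d\kappa,
\]
which is $O(\cE)$ by H\"older's inequality and Lemma~\ref{l:narrow}. By
Lemma~\ref{l:orth}, any other quadruple that contributes is paired. It is paired
in only one way, since otherwise it would be narrow.

Consider the pairing $b_2=-b_1$, $b_4=-b_3$. All quadruples of this form together
contribute $\int_KR_{12}R_{34}$, where
$R_{12}(\kappa)=d\sum_bu_1(\kappa e_b)u_2(J\kappa e_b)$ and $R_{34}$ is defined
likewise. By Proposition~\ref{p:structure}(2), $R_{12}$ is the function $R$ of
Lemma~\ref{l:radon} for
\[
\nu(\xi)=\sum_eu_1(e)u_2(Je),
\]
where $e$ runs over an orthonormal basis of $V_\xi$. Here $\sum\nu=[u_1,u_2]$ and
$|\nu_j(\xi)|^2\le w_{u_1}(\xi)w_{u_2}(-\xi)$. Hence
$\int_KR_{12}R_{34}=[u_1,u_2][u_3,u_4]+O(\cE)$.

It remains to remove the narrow quadruples from this expression. If $\nu'$ is the
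analogue of $\nu$ for $u_3,u_4$, they contribute
\[
\frac{|\cO_n|}{\phi(p^n)}\sum_{\xi\in\cO_n}\nu(\xi)\big(\nu'(\xi)+\nu'(-\xi)\big)
\ll\cE.
\]
The other two pairings are treated in the same way.
\end{proof}

\section{Some bounds via the Fourier expansion}

For $v\in\pi_p$, let $\varphi_v\in\pi$ be the automorphic form with component $v$
at $p$ and with the same components as the newform elsewhere. Then
$v\mapsto\varphi_v$ is an isometry. For $g\in\SL_2(\R)$ we define a functional on
$V$ by
\[
u_g(v)=d^{-1/2}\varphi_v(g).
\]
It satisfies $u_{\gamma g}(\gamma v)=u_g(v)$ for $\gamma\in\SL_2(\Z)$. For
$z=x+iy$ we write $u_z=u_g$ with $g=y^{-1/2}\sm yx01$, and we put
\[
w_z=w_{u_z},\qquad\Phi(z)=\|u_z\|^2.
\]
Then $w_{\gamma z}(\gamma\cdot\xi)=w_z(\xi)$. The functions $\Phi$ and
$\cE(u_z)$ are $\SL_2(\Z)$-invariant, and $\Phi$ has mean $1$.

Write a positive integer as $r=p^ir'$ with $p\nmid r'$. The Whittaker expansion
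of $\varphi_v$ gives
\begin{equation}\label{e:fourier}
u_z=\rho\sqrt{\frac yq}\,\sum_{r\ge1}W\Big(\frac{ry}q\Big)
e\Big(\frac{rx}q\Big)A_r,\qquad
A_r(v)=\lambda(r')\sqrt{\frac{p^i}d}\;v\Big(\frac rq\Big).
\end{equation}
Here $W(t)=t^{(k-1)/2}e^{-2\pi t}\ll e^{-4t}$, and
$|\rho|^2\asymp L(1,\ad f)^{-1}$ by the Rankin--Selberg method.

The sum $\sum_e|e(y)|^2$ depends only on $|y|_p$. So Lemma~\ref{l:tail} gives
$\|A_r\|\ll|\lambda(r')|$, and $\|A_r\|=\|A_1\||\lambda(r)|$ when $p\nmid r$. The
functional $A_r$ transforms under $\sn(\Z_p)$ by the character
$x\mapsto\psi(rx/q)$. Consequently
\begin{equation}\label{e:orthA}
\langle A_r,A_s\rangle=0\ \text{ unless }q\mid r-s,\qquad
[A_r,A_s]=0\ \text{ unless }q\mid r+s.
\end{equation}

The following lemma is proved by the argument of Hoffstein and
Lockhart~\cite{HL}, in the form given in \cite[Lemma 2.1]{Zh}.

\begin{lemma}\label{l:rho}
We have $|\rho|^2\ll(\log q)\exp\big(-\sum_{\ell\le q}\lambda(\ell)^2/\ell\big)$.
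\end{lemma}

\begin{proof}
Let $\mathcal L(s)=\sum b(r)r^{-s}$ be $\zeta(s)L(s,\ad f)$ with the factor at
$p$ removed. The function $b$ is multiplicative and nonnegative, and
$b(\ell)=\lambda(\ell)^2$ at primes. As $f$ has no complex multiplication, the
appendix to \cite{HL} shows that $L(s,\ad f)$ has no zero in $[\beta,1]$, where
$\beta=1-c/\log q$ for a small constant $c>0$. Thus $\mathcal L(\beta)\le0$. Take
$R=q^A$ with $A$ large and fixed. Shifting a contour to the critical line gives
\[
\sum_rb(r)r^{-\beta}e^{-r/R}
=\Gamma(1-\beta)R^{1-\beta}\operatorname*{Res}_{s=1}\mathcal L(s)
+\mathcal L(\beta)+o(1)\le O\big(L(1,\ad f)\log q\big)+o(1).
\]
Give each squarefree $r$ with no prime factor above $q$ the weight $b(r)/r$. The
weighted mean of $\log r$ is $O(\log q)$, so at least half of the weight lies on
$r\le R$. The left side is therefore
$\gg\prod_{\ell\le q}(1+\lambda(\ell)^2/\ell)$.
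\end{proof}

We use the following special case of Henriot's uniform version of the
Nair--Tenenbaum bound \cite[Theorem 5 and its corollaries]{He}. Let
$Q_1(t)=Ht+a$ and $Q_2(t)=Ht+a+h$ be primitive integer polynomials with $h\ne0$,
without integer roots, and with coefficients of size at most $T^A$. Then for
$T\ge2$,
\begin{equation}\label{e:henriot}
\sum_{T<t\le2T}\big|\lambda(|Q_1(t)|)\lambda(|Q_2(t)|)\big|
\ll_A\Delta(hH)\frac T{(\log T)^2}
\exp\Big(2\sum_{\ell\le T}\frac{|\lambda(\ell)|}\ell\Big),
\end{equation}
where $\Delta(h)=\prod_{\ell\mid h}(1+1/\ell)^{C_0}$ for an absolute constant
$C_0$. The bound is uniform over multiplicative functions bounded by $\tau$. Note
that $\sum_{1\le h\le R}\Delta(h)^2\ll R$. Put
\[
\fD=\sum_{\ell\le q}\frac{(|\lambda(\ell)|-1)^2}\ell.
\]

\begin{proposition}\label{p:fourier}
Let $H=p^j$ with $1\le j\le n$.
\begin{enumerate}
\item For $y\ge1/p$ and every residue class $a$ modulo $H$,
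\[
\sum_{\xi\in\cO_j,\ \xi_{21}=a}w_z(\xi)
\ll p^\epsilon\Big(1+\frac1y\Big)\Big(\frac1H+\frac yq\Big)e^{-y/q}.
\]
\item For $y\ge1/2$ we have $\Phi(z)\ll\min(p^\epsilon,y^{1/4})$.
\item Fix $y_0>0$. If $y_0\le y\le q^{1/4}$, $p\nmid a$, and $h$ is a nonzero
multiple of $p$, then
\[
|\rho|^2\,\frac yq\sum_{\substack{r\ge1\\r\equiv a\,(H)}}
|\lambda(r)\lambda(|r+h|)|\,e^{-4(r+|r+h|)y/q}
\ll_{y_0}\frac{\Delta(h)}H\,e^{-\fD}\,e^{-|h|y/q}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The left side of (1) is the squared norm of the part of \eqref{e:fourier} with
$r\equiv a\pmod H$. We apply \eqref{e:orthA}, and then the Cauchy--Schwarz
inequality within each class modulo $q$. This gives the bound
\begin{equation}\label{e:class}
\ll|\rho|^2\,\frac yq\Big(1+\frac1y\Big)
\sum_{r\equiv a\,(H)}\lambda(r')^2e^{-4ry/q}.
\end{equation}
Deligne's bound and Lemma~\ref{l:rho} now give (1). Summing \eqref{e:class} over
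$a$ gives $\Phi(z)\ll p^\epsilon$ for $y\ge1/2$.

To finish (2), it suffices to show that $\Phi(z)\ll1$ for $1/2\le y\le\sqrt q$.
The terms with $p\mid r$ contribute $o(1)$ by (1). For the others we use the
standard bound
\[
\sum_{r\le R}\lambda(r)^2\ll\frac R{\log R}
\exp\Big(\sum_{\ell\le R}\frac{\lambda(\ell)^2}\ell\Big)
\]
(see \cite[Chapter III.3]{Te}). With Lemma~\ref{l:rho} it gives
$|\rho|^2\sum_{r\le R}\lambda(r)^2\ll R(1+R/q)$ for $R\ge\sqrt q$. We conclude by
partial summation.

For (3), note that $4(r+|r+h|)\ge r+3|h|$ and that $e^{-\fD}\gg1/\log q$. If
$|h|>q^{3/2}$, Deligne's bound is enough. Otherwise it suffices to show that
\[
|\rho|^2\sum_{r\le R,\ r\equiv a\,(H)}|\lambda(r)\lambda(|r+h|)|
\ll\Delta(h)\,\frac RH\Big(1+\frac Rq\Big)e^{-\fD}\qquad(R\ge q^{3/4}).
\]
Write $r=Ht+a$ with $0<a<H$. We have $R/H\ge R^{1/3}$, so the terms with
$t\le(R/H)^{1/2}$ may be estimated trivially. To the others we apply
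\eqref{e:henriot} on dyadic intervals. The claim follows from Lemma~\ref{l:rho},
Mertens' theorem and the identity $2|\lambda|-1-\lambda^2=-(|\lambda|-1)^2$.
\end{proof}

Every limit statement below may be checked along subsequences. So from now on we
assume that \emph{either $\fD\to\infty$ or $\fD$ is bounded}. In the second case,
implied constants may depend on the bound.

\section{Equidistribution at level one}

In this section we evaluate the main terms of Proposition~\ref{p:pairing}.

\begin{proposition}\label{p:que}
Fix $g,g'\in\SL_2(\R)$. As functions of $x\in X$,
\[
\langle u_{xg},u_{xg'}\rangle\to C(g,g')\qquad\text{and}\qquad
[u_{xg},u_{xg'}]\to0\qquad\text{in }L^2(X).
\]
\end{proposition}

We need two known results. Let $\sigma$ be a fixed cuspidal representation of
$\PGL_2(\A)$ of level one. Soundararajan's weak subconvexity theorem
\cite[Theorem 1]{So}, applied as in \cite{Ne1,NPS} and combined with
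Lemma~\ref{l:types}, gives
\begin{equation}\label{e:weak}
L(\tfrac12,\ad f\times\sigma)\ll_\sigma\frac q{(\log q)^{1-\epsilon}},\qquad
L(\tfrac12+it,\ad f)\ll\frac{q^{1/2}(1+|t|)^{3/4}}{(\log q)^{1-\epsilon}}.
\end{equation}
Next, let $\Psi=\otimes\Psi_v$ be a vector in $\pi\otimes\pi\otimes\sigma$ that is
a spherical unit vector at every place other than $p$ and $\infty$. Ichino's
formula~\cite{Ic} gives
\begin{equation}\label{e:ichino}
\Big|\int_{\PGL_2(\Q)\backslash\PGL_2(\A)}\Psi\Big|^2
\ll_\sigma\frac{|L(\frac12,\ad f\times\sigma)|}{L(1,\ad f)^2}\,|I_\infty I_p|,
\qquad I_v=\int_{\PGL_2(\Q_v)}\langle h\Psi_v,\Psi_v\rangle\,dh,
\end{equation}
where $\PGL_2(\Z_p)$ has volume $1$. We have omitted the local $L$-factors at
$p$, which are $\asymp1$.

\begin{lemma}\label{l:cusp}
Suppose that $\fD$ is bounded. Then $L(1,\ad f)\gg(\log q)^{-\epsilon}$. For each
fixed form $\Theta$ of level one in $\sigma$, the integrals over $X$ of
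$\Theta\Phi$ and of $\Theta(x)[u_{xg},u_{xg'}]$ tend to zero.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
\sum_{\ell\le q}\frac{\lambda(\ell)^2-1}\ell
\ge2\sum_{\ell\le q}\frac{|\lambda(\ell)|-1}\ell
\ge-O\big(\sqrt{\log\log q}\,\big).
\]
So Lemma~\ref{l:rho} gives the first claim.

Both integrals have the form \eqref{e:ichino}, with $\Psi_\infty$ fixed up to a
scalar of modulus one and
$\Psi_p=d^{-1}\sum_ee\otimes Je\otimes\Theta_p$. Hence
\[
\langle h\Psi_p,\Psi_p\rangle
=d^{-2}\langle h\Theta_p,\Theta_p\rangle\sum_{e,e'}|\langle he,e'\rangle|^2.
\]
This depends only on the double coset of $h$ under $K$, so take $h=\sa(p^{-j})$
with $j\ge0$. The vectors $he$ are orthonormal and supported on $qy\in p^j\Z_p$.
By Bessel's inequality and Lemma~\ref{l:tail}, the double sum is $\ll qp^{-j}$.
The double coset has volume $\ll p^j$, and the Kim--Sarnak bound~\cite{KS} gives
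$\langle h\Theta_p,\Theta_p\rangle\ll p^{-j/4}$. Thus $I_p\ll1/q$, and the right
side of \eqref{e:ichino} is $\ll(\log q)^{-1+\epsilon}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:que}]
By Proposition~\ref{p:fourier}(2), both functions are dominated by a fixed
element of $L^2(X)$. So pointwise convergence is enough. The vector-valued
functions $\mathbf f(z)=y^{-k/2}u_z$ are holomorphic and locally uniformly
bounded. By Montel's theorem we may assume that
$\langle\mathbf f(z),\mathbf f(z')\rangle$ and $[\mathbf f(z),\mathbf f(z')]$
converge locally uniformly. Let $\Phi_\infty$ be the limit of $\Phi$.

We claim that $\Phi_\infty$ is constant and that $[u_z,u_{z'}]\to0$. Granting
this, $\Phi_\infty=1$ by dominated convergence. A function that is holomorphic in
$z$ and antiholomorphic in $z'$ is determined by its values at $z=z'$. So
$\langle\mathbf f(z),\mathbf f(z')\rangle\to((z-\overline{z'})/2i)^{-k}$. Since
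$u_g=j(g,i)^{-k}\mathbf f(gi)$ and $C(xg,xg')=C(g,g')$, the Proposition follows.

In proving the claim we may drop the terms with $p\mid r$ from
\eqref{e:fourier}, by Proposition~\ref{p:fourier}(1).

Suppose first that $\fD\to\infty$. By \eqref{e:orthA}, the terms with $r\ne s$ in
$\Phi(z)$, and all the terms in $[u_z,u_{z'}]$, have $s=|r+h|$ for a nonzero
multiple $h$ of $q$. Apply Proposition~\ref{p:fourier}(3) with $H=p$ and
$y=\min(\Im z,\Im z')$, and sum over $a$ and $h$. These terms contribute
$O_{z,z'}(e^{-\fD})$. The terms with $r=s$ in $\Phi(z)$ do not depend on $\Re z$.
Hence $\Phi_\infty$ is invariant under all real translations as well as under
$\SL_2(\Z)$, and so it is constant.

Suppose now that $\fD$ is bounded. Up to $o(1)$, the constant Fourier coefficient
of $\Phi$ is
\[
\|A_1\|^2|\rho|^2\,\frac yq\sum_r\lambda(r)^2W(ry/q)^2.
\]
Apart from the factor at $p$, the series $\sum\lambda(r)^2r^{-s}$ equals
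$\zeta(s)L(s,\ad f)/\zeta(2s)$. Apply Mellin inversion and shift the contour to
$\Re s=1/2$. The pole at $s=1$ gives a term that does not depend on $y$. The
remaining integral is $O(y^{1/2}(\log q)^{-1+\epsilon})$, by \eqref{e:weak} and
Lemma~\ref{l:cusp}. So $\Phi_\infty$ differs from a constant by a cuspidal
element of $L^2(X)$, which vanishes by Lemma~\ref{l:cusp}. The function
$x\mapsto[u_{xg},u_{xg'}]$ is itself cuspidal, because its Fourier frequencies
$(r+s)/q$ are positive. Its limit also vanishes by Lemma~\ref{l:cusp}.
\end{proof}

\section{A counting result}

Let $H=p^j$ with $1\le j\le n$. Call $\xi\in\cO_j$ \emph{exceptional} if some
primitive vector $v\in\Z^2$ with $|v|\le p^{1/10}$ is an eigenvector of $\xi$
modulo $p$.

\begin{proposition}\label{p:count}
Let $S\subseteq\cO_j$, let $\xi\in\cO_j$ be non-exceptional, and let $1<B\le H$.
The number of $\gamma\in M_2(\Z)$ with $|\gamma|\le B$, $p\nmid\det\gamma$ and
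$\gamma\cdot\xi\in S$ is
\[
\ll\frac{B^4|S|}{H^2}+H^{2+\epsilon}+B^2Hp^{-1/5}.
\]
\end{proposition}

\begin{proof}
Fix $\xi'=\kappa\cdot\xi$ in $S$. The integer matrices with
$\gamma\xi\equiv\xi'\gamma\pmod H$ are those that reduce to an element of
$\kappa(\Z/H)[\xi]$. They form a lattice of index $H^2$. Suppose that
$\tr(\delta\gamma)\equiv0\pmod H$ for all such $\gamma$. Then $\delta\kappa$ is
traceless and anticommutes with $\xi$ modulo $H$, so
\begin{equation}\label{e:dual}
\xi\delta\equiv-\delta\xi'\pmod H.
\end{equation}
Majorize the unit cube in $\R^4$ by a nonnegative Schwartz function whose Fourier
transform is supported in the unit cube, and apply Poisson summation. With
$R=H/B$, the number to be estimated is
\[
\ll\frac{B^4}{H^2}\Big(|S|+\sum_{0<|\delta|\le R}c(\delta)\Big),
\]
where $\delta\in M_2(\Z)$ and $c(\delta)$ is the number of $\xi'\in\cO_j$ that
satisfy \eqref{e:dual}.

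Write $\delta=p^i\delta_0$ with $\delta_0\not\equiv0\pmod p$. Since $R<H$, we have
$i<j$. Let $\diag(1,p^l)$ be the Smith normal form of $\delta_0$ over $\Z_p$,
where $l=\infty$ is allowed. In suitable bases, \eqref{e:dual} determines the
first row of $\xi'$ modulo $p^{j-i}$, and it determines $p^l\xi'_{21}$ modulo
$p^{j-i}$. Each element of $\cO_{j-i}$ has $p^{2i}$ lifts to $\cO_j$. Therefore
\[
c(\delta)\le p^{2i}\,p^{\min(l,\,j-i)}.
\]

There are $O(T^{2+\epsilon})$ integer matrices of size at most $T$ with a given
nonzero determinant. So the sum of $p^l$ over the nonsingular $\delta_0$ with
$|\delta_0|\le T$ is $O(T^{4+\epsilon})$. Taking $T=R/p^i$ and summing over $i$, we
find that the nonsingular $\delta$ contribute $O(R^4H^\epsilon)$ to
$\sum c(\delta)$.

A singular $\delta$ has the form $v\,{}^tv'$, with $v$ primitive, $v'\ne0$ and
$|v||v'|\le R$. For a given $v$ these matrices contribute
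\[
\ll\sum_{i\ge0}Hp^i\Big(\frac R{p^i|v|}\Big)^2\ll\frac{HR^2}{|v|^2}.
\]
They contribute nothing unless $v$ is an eigenvector of $\xi$ modulo $p$, because
\eqref{e:dual} forces $\xi$ to preserve the image of $\delta_0$ modulo $p$. Such
vectors $v$ lie in at most two lattices of index $p$, and $|v|>p^{1/10}$ by
hypothesis. A lattice of index $p$ contains $O(1+T^2/p)$ primitive vectors of
size at most $T$. Hence $\sum|v|^{-2}\ll p^{-1/5}+p^{-1}\log H\ll p^{-1/5}$, which
completes the proof.
\end{proof}

\section{The bound via amplification}

We can now dispose of the error term in Proposition~\ref{p:pairing}.

\begin{proposition}\label{p:energy}
We have $\int_\cF\cE(u_z)\,d\mu(z)\to0$.
\end{proposition}

Throughout this section, $H=p^j$ with $1\le j\le n$, and
\[
Y=p^{1/200},\qquad\cF_Y=\{z\in\cF:y\le Y\}.
\]

\begin{lemma}\label{l:amplifier}
Suppose that $\fD$ is bounded. Then there is an $L$ with
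$Hp^{-1/9}\le L\le Hp^{-1/10}$ and $\sum_{r\le L}|\lambda(r)|\gg L^{1-\epsilon}$.
\end{lemma}

\begin{proof}
The sum of $1/\ell$ over the primes $\ell\le q$ with $|\lambda(\ell)|<1/2$ is at
most $4\fD$. So if $c>0$ is a sufficiently small constant, there is an interval
$(P,2P]\subset[p^c,p^{1/100}]$ in which at least half of the primes satisfy
$|\lambda(\ell)|\ge1/2$. Some power $L=(2P)^t$ lies in the required range, and
$t=O(1)$. The products of $t$ distinct such primes contribute
$\gg(P/\log P)^t$.
\end{proof}

\begin{lemma}\label{l:mass}
Suppose that $\fD$ is bounded. If $S\subseteq\cO_j$ and $|S|\ll HY^2$, then
\[
\int_{\cF_Y}\sum_{\xi\in S}w_z(\xi)\,d\mu(z)\ll p^{-1/30}.
\]
\end{lemma}

\begin{proof}
We first remove the exceptional points. Let $v$ be primitive with
$|v|\le p^{1/10}$, and choose $\gamma\in\SL_2(\Z)$ with $\gamma v={}^t(1,0)$. If
$v$ is an eigenvector of $\xi$ modulo $p$, then $p$ divides the lower left entry
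of $\gamma\cdot\xi$. For $z\in\cF_Y$ we have $p^{-1/5}Y^{-1}\ll\Im\gamma z\le Y$.
Apply Proposition~\ref{p:fourier}(1) at $\gamma z$, with modulus $p$ and $a=0$.
It shows that these $\xi$ have total mass $\ll p^{-4/5+\epsilon}Y$ at $z$. There
are $O(p^{1/5})$ vectors $v$, so the exceptional points contribute
$O(p^{-1/2})$. We may therefore assume that $S$ contains none.

Let $\mathcal H$ be the Hilbert space of maps $g\mapsto U_g$ from $\SL_2(\R)$ to
the dual of $V$ that satisfy $U_{\gamma g}(\gamma v)=U_g(v)$ for
$\gamma\in\SL_2(\Z)$ and are square integrable on $X$. For $p\nmid r$ let
$\mathcal M_r$ be the set of integer matrices of determinant $r$, and put
\[
(T_rU)_g(v)=r^{-1/2}\sum_{\gamma\in\SL_2(\Z)\backslash\mathcal M_r}
U_{\gamma g/\sqrt r}(\gamma v).
\]
We may identify $\mathcal H$ with the space of $K$-equivariant maps from $V$ to
the functions in $L^2(\PGL_2(\Q)\backslash\PGL_2(\A))$ that are unramified at the
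primes other than $p$. The $T_r$ then become the usual Hecke operators. So they
are self-adjoint and satisfy the Hecke relations, and $T_ru=\lambda(r)u$. No
one-dimensional automorphic representation contains $V$, so
$\|T_r\|\ll r^{7/64+\epsilon}$ by \cite{KS}.

Define an orthogonal projection $\Pi$ on $\mathcal H$ as follows. If
$gi\in\cF_Y$, we restrict $U_g$ to $\bigoplus_{\xi\in S}V_\xi$. If
$gi\in\cF\setminus\cF_Y$, we replace $U_g$ by zero. We extend this rule by
equivariance. We must bound $M=\|\Pi u\|^2$.

Take $L$ from Lemma~\ref{l:amplifier} and put
$\mathcal A=\sum_{r\le L,\,p\nmid r}\operatorname{sgn}(\lambda(r))T_r$. Then
$\mathcal Au=\Lambda u$ with $\Lambda\gg L^{1-\epsilon}$. By the Hecke relations,
\[
\mathcal A^2=\sum_{r\le L^2,\ p\nmid r}y_rT_r,\qquad y_r\ll p^\epsilon Lr^{-1/2}.
\]
Since $\|u\|=1$ and $\Lambda M=\langle u,\mathcal A\Pi u\rangle$, we obtain
\begin{equation}\label{e:amp}
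\Lambda^2M^2\le\|\mathcal A\Pi u\|^2
\ll p^\epsilon L\sum_{r\le L^2,\ p\nmid r}r^{-1/2}|\langle T_r\Pi u,\Pi u\rangle|.
\end{equation}
By the bound for $\|T_r\|$, the terms with $r\le H^{4/3}$ contribute
$O(MH^{13/16+\epsilon})$ to the last sum.

For the other terms, let $n_r(z,\xi)$ be the number of $\gamma\in\mathcal M_r$
with $\gamma z\in\cF_Y$ and $\gamma\cdot\xi\in S$. In the inner product, such a
$\gamma$ contributes at most
$r^{-1/2}(w_z(\xi)w_{\gamma z}(\gamma\cdot\xi))^{1/2}$ at $(z,\xi)$. We use
$2\sqrt{ww'}\le w+w'$ and the symmetry $\gamma\mapsto r\gamma^{-1}$ of the Hecke
correspondence. This gives
\[
|\langle T_r\Pi u,\Pi u\rangle|
\ll r^{-1/2}\int_{\cF_Y}\sum_{\xi\in S}w_z(\xi)\,n_r(z,\xi)\,d\mu(z).
\]
If both $z$ and $\gamma z$ lie in $\cF_Y$, then $|\gamma|\ll Y\sqrt r$. We apply
Proposition~\ref{p:count} to each dyadic range of $r$, with
$B\asymp Y\sqrt r\le YL=o(H)$. For $z\in\cF_Y$ and $\xi\in S$ it gives
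\[
\sum_{\substack{H^{4/3}<r\le L^2\\p\nmid r}}\frac{n_r(z,\xi)}r
\ll p^\epsilon Y^2\Big(\frac{Y^2L^2|S|}{H^2}+H^{2/3}+Hp^{-1/5}\Big).
\]
Inserting these bounds in \eqref{e:amp}, and using $H\ge p$, we find that
\[
M\ll p^\epsilon Y^6\Big(\frac{H^{13/16}}L+\frac LH+\frac{Hp^{-1/5}}L\Big)
\ll p^{\epsilon+\frac3{100}}
\big(p^{\frac19-\frac3{16}}+p^{-\frac1{10}}+p^{\frac19-\frac15}\big)
\ll p^{-1/30}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:energy}]
Since $n$ is fixed, it suffices to treat
$\cE_j(z)=H\sum_{\xi\in\cO_j}w_z(\xi)^2$ for a single $j$. By
Proposition~\ref{p:fourier}(1) and the inequality $q/H\ge p$,
\begin{equation}\label{e:flat}
H\,w_z(\xi)\ll p^\epsilon(1+y/p)\,e^{-y/q}\qquad(z\in\cF).
\end{equation}
As $\sum_\xi w_z(\xi)=\Phi(z)\ll p^\epsilon$, the region $y>Y$ contributes
$O(p^\epsilon/Y)$. It remains to integrate over $\cF_Y$.

Suppose first that $\fD$ is bounded. Let $S$ be the set of $\xi\in\cO_j$ such that
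$w_z(\xi)\ge1/(HY)$ for some $z\in\cF_Y$. The function $y^{-k}w_z(\xi)$ is a sum of
squared moduli of holomorphic functions. So $w_z(\xi)$ is bounded by a constant
times its integral over the hyperbolic disc of radius $1$ about $z$. The union of
these discs has area $O(\log Y)$, and $\Phi\ll Y^{1/4}$ on it. Hence
$|S|\ll HY^2$. By \eqref{e:flat} and Lemma~\ref{l:mass}, the points of $S$
contribute $O(p^{\epsilon-1/30})$. The other points contribute at most
$Y^{-1}\int_\cF\Phi\,d\mu\ll Y^{-1}$.

Suppose now that $\fD\to\infty$, and let $z\in\cF_Y$. The points with
$p\mid\xi_{21}$ contribute $O(p^{\epsilon-1})$ to $\cE_j(z)$, by \eqref{e:flat}
and Proposition~\ref{p:fourier}(1). Fix a unit $a$ modulo $H$, and let $u^{(a)}$
be the part of \eqref{e:fourier} with $r\equiv a\pmod H$. The points with
$\xi_{21}=a$ are parametrized by $\xi_{11}\in\Z/H$, and $\sa(1+tq/H)$ acts on
$V_\xi$ by $\psi(t\xi_{11}/H)$. Parseval's identity gives
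\[
H\sum_{\xi_{21}=a}w_z(\xi)^2=\sum_{t\bmod H}|c(a,t)|^2,\qquad
c(a,t)=\big\langle u^{(a)}\circ\sa(1+tq/H),\,u^{(a)}\big\rangle.
\]
We have $c(a,0)\ll p^\epsilon/H$. When $c(a,t)$ is expanded by
\eqref{e:fourier}, a pair $(r,s)$ contributes only if
$s\equiv r+atq/H\pmod q$. Thus $s-r=hq/H$ with $h\equiv at\pmod H$. For $t\ne0$,
Proposition~\ref{p:fourier}(3) gives
\[
c(a,t)\ll\frac{e^{-\fD}}H\sum_{h\equiv at\,(H)}\Delta(h)\,e^{-|h|/(2H)}.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{t\ne0}|c(a,t)|^2\ll\frac{e^{-2\fD}}{H^2}
\sum_{h\ne0}\Delta(h)^2e^{-|h|/(2H)}\ll\frac{e^{-2\fD}}H.
\]
Summing over $a$, we obtain $\cE_j(z)\ll p^{\epsilon-1}+e^{-2\fD}$ uniformly on
$\cF_Y$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The form $\varphi_{v_0}$ is a right translate, by an element of $\GL_2(\Q_p)$, of
the adelization of $f$. Moreover
$\overline{u(\kappa v_0)}=\bar u(\kappa v_0)$ for every functional $u$. So by
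strong approximation, the integral in part (2) equals
\[
\int_Xd^2\int_Ku_{xg_1}(\kappa v_0)\,u_{xg_2}(\kappa v_0)\,
\bar u_{xg_3}(\kappa v_0)\,\bar u_{xg_4}(\kappa v_0)\,d\kappa\,dx.
\]
Apply Proposition~\ref{p:pairing} to the inner integral. The error term has
integral $o(1)$, by Proposition~\ref{p:energy} and the invariance of the measure
on $X$. The main terms are
\[
[u_{xg_1},u_{xg_2}]\,\overline{[u_{xg_3},u_{xg_4}]}
+\langle u_{xg_1},u_{xg_3}\rangle\langle u_{xg_2},u_{xg_4}\rangle
+\langle u_{xg_1},u_{xg_4}\rangle\langle u_{xg_2},u_{xg_3}\rangle.
\]
By Proposition~\ref{p:que}, they converge in $L^1(X)$ to
$C(g_1,g_3)C(g_2,g_4)+C(g_1,g_4)C(g_2,g_3)$. This proves (2). Part (1) is the
case $g_1=g_2=g_3=g_4=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zeros}]
Let $B_1,B_2,\dots$ be the closed Euclidean discs in $\H$ with rational centre
and radius. Let $a_l(x)$ be the $\mu$-average of $y^k|(f|_kx)(z)|^2$ over
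$z\in B_l$. As a function of $x$ it has mean $1$. Fix $k$ and let $p\to\infty$. By
Theorem~\ref{t:main} and bounded convergence, the variance of $a_l$ tends to the
average over $B_l\times B_l$ of
\[
\left(\frac{4\Im z\Im z'}{|z-\overline{z'}|^2}\right)^k,
\]
uniformly in $f$. This average tends to zero as $k\to\infty$. Choose $p_0(k)$ so
that, for $p\ge p_0(k)$ and all $l\le k$, the variance is within $1/k$ of its
limit.

Along a sequence as in the Theorem, every $a_l$ then tends to $1$ in probability.
Choose a random point $x$ independently for each term of the sequence. Every
subsequence has a further subsequence along which, almost surely, $a_l(x)\to1$
for all $l$. We fix such an outcome and argue as in \cite{Ru}.

The functions $s_k=k^{-1}\log\big|(f|_kx)\big|^2$ are subharmonic. By the mean
value inequality on small discs, they are locally uniformly bounded above, and
$\limsup s_k\le-\log y$. Also $\liminf\sup_{B_l}(s_k+\log y)\ge0$ for each $l$. By
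\cite[Theorem 4.1.9]{Hor}, the sequence $(s_k)$ is precompact in
$L^1_{\mathrm{loc}}$, and each subharmonic limit $s$ satisfies $s\le-\log y$ and
$\sup_{B_l}(s+\log y)\ge0$ for all $l$. Upper semicontinuity forces $s=-\log y$.
Taking Laplacians, we get $Z_f(x;\omega)\to\int\omega\,d\mu$.

Thus $Z_f(x;\omega)$ tends to $\int\omega\,d\mu$ in probability. We may assume
that $\omega\ge0$. Then $Z_f(x;\omega)\ge0$, and by the valence formula its mean
is at most $\int\omega\,d\mu$. So the convergence also holds in $L^1$.

Finally, let $\varphi$ be a bounded uniformly continuous function on
$\SL_2(\Z)\backslash\H$. Take $\omega\ge0$ radial about $i$, with integral $1$. By
what we have shown, $\int\varphi(xi)Z_f(x;\omega)\,dx$ tends to the mean of
$\varphi$. By unfolding, this integral equals
\[
\frac{4\pi}{k\,\mu(\Gamma_0(N)\backslash\H)}\sum_z(\varphi*\omega)(z),
\]
where $z$ runs over the zeros of $f$ on $\Gamma_0(N)\backslash\H$, weighted as in
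the valence formula. Shrinking the support of $\omega$ gives the last assertion.
\end{proof}

\begin{thebibliography}{HNS19}

\bibitem[ABL18]{ABL} M. Ab\'ert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions
and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem[Blo13]{Bl} V. Blomer, \emph{On the 4-norm of an automorphic form},
J. Eur. Math. Soc. 15 (2013).

\bibitem[BKY13]{BKY} V. Blomer, R. Khan and M. Young, \emph{Distribution of mass of
holomorphic cusp forms}, Duke Math. J. 162 (2013).

\bibitem[BL03]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum
limits}, Comm. Math. Phys. 233 (2003).

\bibitem[BK15]{BK1} J. Buttcane and R. Khan, \emph{$L^4$-norms of Hecke newforms of
large level}, Math. Ann. 362 (2015).

\bibitem[BK17]{BK2} J. Buttcane and R. Khan, \emph{On the fourth moment of
Hecke--Maass forms and the random wave conjecture}, Compos. Math. 153 (2017).

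\bibitem[Cas73]{Ca} W. Casselman, \emph{On some results of Atkin and Lehner},
Math. Ann. 201 (1973).

\bibitem[C\'or77]{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the
spherical summation multipliers}, Amer. J. Math. 99 (1977).

\bibitem[Fis26]{Fi} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth
aspect}, arXiv:2602.19646.

\bibitem[Hen12]{He} K. Henriot, \emph{Nair--Tenenbaum bounds uniform with respect
to the discriminant}, Math. Proc. Cambridge Philos. Soc. 152 (2012); erratum,
157 (2014).

\bibitem[HL94]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms
and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and
D. Lieman, Ann. of Math. 140 (1994).

\bibitem[Hol10]{Ho} R. Holowinsky, \emph{Sieving for mass equidistribution},
Ann. of Math. 172 (2010).

\bibitem[HS10]{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution
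for Hecke eigenforms}, Ann. of Math. 172 (2010).

\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The analysis of linear partial
differential operators I}, Springer, 1983.

\bibitem[HNS19]{HNS} Y. Hu, P. Nelson and A. Saha, \emph{Some analytic aspects of
automorphic forms on $\GL(2)$ of minimal type}, Comment. Math. Helv. 94 (2019).

\bibitem[HK20]{HK} P. Humphries and R. Khan, \emph{On the random wave conjecture
for dihedral Maa{\ss} forms}, Geom. Funct. Anal. 30 (2020).

\bibitem[Ich08]{Ic} A. Ichino, \emph{Trilinear forms and the central values of
triple product $L$-functions}, Duke Math. J. 145 (2008).

\bibitem[IS95]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of
eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[KNS22]{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions,
fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.

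\bibitem[Ki23]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms},
arXiv:2302.02625.

\bibitem[Kim03]{KS} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$
and the symmetric fourth of $\GL_2$}, with Appendix 2 by H. Kim and P. Sarnak,
J. Amer. Math. Soc. 16 (2003).

\bibitem[Mar16]{Ma} S. Marshall, \emph{Local bounds for $L^p$ norms of Maass forms
in the level aspect}, Algebra Number Theory 10 (2016).

\bibitem[Nel11]{Ne1} P. Nelson, \emph{Equidistribution of cusp forms in the level
aspect}, Duke Math. J. 160 (2011).

\bibitem[Nel18]{Ne2} P. Nelson, \emph{Microlocal lifts and quantum unique
ergodicity on $\GL_2(\Q_p)$}, Algebra Number Theory 12 (2018).

\bibitem[NPS14]{NPS} P. Nelson, A. Pitale and A. Saha, \emph{Bounds for
Rankin--Selberg integrals and quantum unique ergodicity for powerful levels},
J. Amer. Math. Soc. 27 (2014).

\bibitem[Rud05]{Ru} Z. Rudnick, \emph{On the asymptotic distribution of zeros of
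modular forms}, Int. Math. Res. Not. (2005).

\bibitem[Sah17a]{Sa1} A. Saha, \emph{On sup-norms of cusp forms of powerful level},
J. Eur. Math. Soc. 19 (2017).

\bibitem[Sah17b]{Sa2} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of
powerful level}, Algebra Number Theory 11 (2017).

\bibitem[Sou10]{So} K. Soundararajan, \emph{Weak subconvexity for central values of
$L$-functions}, Ann. of Math. 172 (2010).

\bibitem[Ten15]{Te} G. Tenenbaum, \emph{Introduction to analytic and probabilistic
number theory}, third edition, Amer. Math. Soc., 2015.

\bibitem[Zhu26]{Zh} T. Zhu, \emph{The random wave conjecture for the fourth moment
of Hecke--Maass forms}, arXiv:2612.39693.

\bibitem[Zyg74]{Zy} A. Zygmund, \emph{On Fourier coefficients and transforms of
functions of two variables}, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
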